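\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{intro}{Theorem}[section]
\newtheorem{lintro}[intro]{Lemma}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\qedsymbol}{$\diamondsuit$}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\hip}{\mathbb{H}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sK}{\mathsf{K}}
\DeclareMathOperator{\FV}{FV}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\step}[1]{\medskip\noindent{\sc Step #1.}\quad}

\begin{document}
\title{Lipschitz filling in lattices in semisimple groups and filling above the rank}
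\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that in an irreducible lattice in a semisimple Lie group of rank $k$ every Lipschitz sphere of dimension at most $k-2$ bounds a ball with a comparable Lipschitz constant. The proof also settles the open cases of this statement for $S$-arithmetic groups over global fields. Both the bound and the range of dimensions are optimal. In dimensions above the rank we show that the filling functions of these lattices in Lie groups are polynomially bounded, and we compute their exponents for lattices and horospheres in products of real hyperbolic spaces.
\end{abstract}

\section{Introduction}

This paper estimates the cost of filling spheres and cycles in non-uniform lattices and in some solvable Lie groups. Let $\Gamma$ be a lattice acting on a product $X$ of symmetric spaces and Euclidean buildings, and let $k$ be the rank of $X$. We fix $o\in X$, we call $\hgt(x)=d(x,\Gamma o)$ the {\it height} of $x$, and we put $X_T=\{x\in X\mid \hgt(x)\le T\}$. To fill in $\Gamma$ means to fill at bounded height.

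The cost can be measured in two ways. The first is volume. The {\it filling function} $\FV^n(V)$ is the $n$-volume needed to fill the $(n-1)$-cycles of volume at most $V$, and the Dehn function is its analogue for loops and disks. The second is the Lipschitz constant. A space is {\it Lipschitz $(n-1)$-connected} if for $i\le n$ every $M$-Lipschitz map of $\partial[0,1]^i$ into it extends to a $CM$-Lipschitz map of $[0,1]^i$. This is the finer notion. If a loop of length $\ell$ bounds a $C\ell$-Lipschitz square, then it is filled by $\ell^2$ bricks of bounded size which are moreover arranged in a grid. The same filling therefore has quadratic area and linear diameter, and it contracts the loop in $O(\ell)$ bounded steps through loops of length $O(\ell)$.

For horospheres and for lattices of $\Q$-rank one, both problems are understood below the rank. For $k\ge3$, C.~Dru\c{t}u \cite{Dr} proved that the Dehn function is quadratic for horospheres whose direction is not contained in a factor of rank one or two, and at most $\ell^{2+\varepsilon}$ for irreducible lattices of $\Q$-rank one. R.~Young \cite{Y2} proved Lipschitz $(k-2)$-connectedness for the groups $Sol_{2k-1}$ and for horospheres in Euclidean buildings. E.~Leuzinger and R.~Young \cite{LY1} proved it for horospheres in symmetric spaces.

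For general lattices the cusps are no longer disjoint horoballs. The case $n=1$ is the theorem of Lubotzky, Mozes and Raghunathan \cite{LMR}. After Young's work on $SL_n(\Z)$ \cite{Y1}, Leuzinger and Young \cite{LY2} showed that an irreducible non-uniform lattice in a Lie group of rank $k\geq 3$ has quadratic Dehn function, that $\FV^n$ has order $V^{n/(n-1)}$ for $2\le n<k$, and that $\FV^k$ has order at least $\exp(V^{1/(k-1)})$. Their fillings are random, and they control averages rather than Lipschitz constants. In a recent preprint R.~K\"ohl \cite{Ko} extends these results to $S$-arithmetic groups and matches the lower bound in dimension $k$. He also extends $M$-Lipschitz spheres of dimension at most $k-2$ with Lipschitz constant $M\cdot C^{1+\log^*M}$, where $\log^*$ is the iterated logarithm. The linear bound is left open in \cite[\S1.7]{Ko} for $n\ge2$ and groups of rank at least $2$ over the global field. In dimensions $n>k$ uniform lattices have linear filling functions \cite{L2}. For non-uniform lattices the only general bound that we know of in the literature is exponential (\cite[5.A$_7$]{Gr}, \cite[Corollary 5.4]{L1}).

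Our main result is the linear bound. Let $K$ be a global field, $S$ a finite nonempty set of places containing the archimedean ones, and ${\bf G}$ a simply connected, absolutely almost simple, $K$-isotropic group. Let $X$ be the product of the symmetric spaces and Bruhat--Tits buildings of the factors of $G=\prod_{v\in S}{\bf G}(K_v)$.

\begin{intro}\label{T1}
Let $\Gamma$ be commensurable with ${\bf G}({\mathcal O}_S)$. Suppose that $K$ is a number field, or that ${\bf G}$ has rank at least $2$ over every $K_v$, $v\in S$. Then there is a constant $C$, and for every $T$ there is a $T'$, such that for $1\le n\le k-1$ and $M>0$ every $M$-Lipschitz map $\partial[0,1]^n\to X_T$ extends to a $CM$-Lipschitz map $[0,1]^n\to X_{T'}$.

In particular, for every irreducible non-uniform lattice in a semisimple Lie group of rank $k\ge2$, the thick part $X_0$ of the symmetric space is Lipschitz $(k-2)$-connected.
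\end{intro}

Here and below, semisimple Lie groups are connected, with finite center and no compact factors; the space $X_0$ is recalled in Section \ref{fil}. The hypothesis holds whenever the $K$-rank is at least $2$, so the theorem covers every lattice for which \cite{Ko} leaves the question open. The groups it omits have $K$-rank one over a function field and are treated in \cite{Y2}. The statement fails for $n=k$, where fillings have exponential volume or do not exist (\cite{LY2}, \cite{Ko}).

The next two theorems deal with the dimensions above the rank.

\begin{intro}\label{T2}
Let $\Gamma$ be an irreducible non-uniform lattice in a semisimple Lie group of rank $k\ge2$.
\begin{itemize}
\item[(1)] For every $n>k$ the function $\FV^n_\Gamma$ is bounded by a polynomial.
\item[(2)] For some $n>k$ it has order at least $V\log V$.
\end{itemize}
\end{intro}

Together with the results quoted above, this shows that the rank is the only dimension in which the filling function is not polynomially bounded. We do not determine the exponents for general $\Gamma$. We do determine them for $X=\hip^{a_1+1}\times\dots\times\hip^{a_k+1}$, a product of real hyperbolic spaces. Write the points of the $i$-th factor as $(x_i,2^{t_i})$ in the upper half-space model. For $c_1,\dots,c_k>0$ consider the horosphere ${\mathcal H}=\{\sum c_it_i=0\}$, which is a solvable group $\R^{a_1+\dots+a_k}\rtimes\R^{k-1}$. For $n>k$ put
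$$
\gamma_n=\max\left\{1,\ \max_b\ \frac{\min_i\, b_i/c_i}{\max_i\,(b_i-1)/c_i}\right\},
$$
where $b$ runs over the integer vectors with $1\le b_i\le a_i$ and $\sum b_i=n$. If there is no such vector, $\gamma_n=1$.

\begin{intro}\label{T3}
For $n>k\ge2$ there is a constant $C$ such that
$$
V^{\gamma_n}(\log V)^{-C}\prec \FV^n_{\mathcal H}(V)\prec V^{\gamma_n}(\log V)^{C}.
$$
The same holds, with $c_i=a_i$, for every irreducible non-uniform lattice acting on $X$.
\end{intro}

\noindent{\it Examples}:

\smallskip
(1) Theorem \ref{T1} applies to $SL_m(\Z)$, $SL_m(\Z[1/p])$ and $SL_m({\mathbb F}_q[t])$, $m\ge3$. For instance, the thick part for $SL_4(\Z)$ is Lipschitz $1$-connected.

\smallskip
(2) For $Sol_{2k-1}$ and for the Hilbert modular groups, $\gamma_n=1$ for all $n>k$. If the number field $K$ has a complex place and $k\geq 2$, then for $SL_2({\mathcal O}_K)$ the exponent is $2$ in dimension $[K:\Q]$, and $1$ in all other dimensions above $k$.

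\smallskip
(3) For lattices acting on $(\hip^{a+1})^k$ the exponent is $b/(b-1)$ in dimension $kb$, $2\le b\le a$, and $1$ in all other dimensions above $k$.

\medskip

Here is the plan of the paper. Section \ref{prel} collects facts about flats and about mixing. Mixing is the only deep property of $\Gamma$ used for Theorem \ref{T1}; the filling theorems of \cite{LY2} and \cite{Ko} are not used.

In Section \ref{flats} we study the high points of a random maximal flat. Besides having small density, they split into clusters of various sizes, and two clusters of the same size are very far apart compared with that size. The decomposition is borrowed from multi-scale arguments in probability, such as \cite{Ga}.

Section \ref{below} proves Theorem \ref{T1}. Following \cite{LY1} and \cite{LY2}, we first push an arbitrary filling far away along random geodesic rays. We then flow the result towards one fixed chamber at infinity, which presses each piece of it against a bounded number of random flats. Earlier arguments refill the high parts, and each round of refilling multiplies the Lipschitz constant by a fixed factor. Instead we vary the flow vector, which has $k$ parameters, and steer the $n$-dimensional filling around the clusters. The clusters of the $j$-th size add only $2^{-j}$ to the Lipschitz constant, so the total loss is bounded. This is an analogue of Lipschitz percolation \cite{DDGHS}.

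Section \ref{above} proves Theorems \ref{T2} and \ref{T3}, independently of Sections \ref{flats} and \ref{below}. The Appendix contains the Euclidean general position lemma used for the steering.

\smallskip
{\it Notations}: The letters $C,c$ denote positive constants which may change from line to line. They depend only on the space and on the lattice, never on $T$, $M$ or $V$. Balls $B(x,r)$ are open.

\section{Preliminaries}\label{prel}

\subsection{Filling functions and the thick part}\label{fil}

Chains are compactly supported integral currents. For a space $Y$, $\FV^n_Y(V)$ is the supremum, over the $(n-1)$-cycles of mass at most $V$, of the infimal mass of a filling in $Y$. We write $f\prec g$ if $f(V)\le Cg(CV)+CV$ for all large $V$. By the deformation theorem \cite{FF}, Lipschitz chains and cellular chains give functions of the same order.

\begin{theorem}[\cite{L1}; see also {\cite[\S1.1]{LY2}}]\label{retr}
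Let $\Gamma$ be an irreducible non-uniform lattice in a semisimple Lie group of rank at least $2$. There are a $\Gamma$-invariant submanifold with corners $X_0\subset X$ with compact quotient and a retraction $\rho:X\to X_0$ whose restriction to $X_T$ is $e^{C(T+1)}$-Lipschitz for every $T\geq 0$.
\end{theorem}

By definition $\FV^n_\Gamma=\FV^n_{X_0}$. By the arithmeticity theorem \cite{Ma}, such a lattice acts on $X$ as a group commensurable with some ${\bf G}({\mathcal O}_S)$, where $K$ is a number field and $S$ is the set of archimedean places. So the last statement of Theorem \ref{T1} follows from the first by composing with $\rho$. Commensurable groups have orbits at finite Hausdorff distance. Hence until the end of Section \ref{below} we take $\Gamma={\bf G}({\mathcal O}_S)$, under the hypothesis of Theorem \ref{T1}, with $k\geq 2$.

\subsection{Flats asymptotic to a chamber}\label{ch}

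The space $X$ is CAT(0). Its boundary $\partial_\infty X$, with the Tits metric $d_T$, is a CAT(1) spherical building of dimension $k-1$. The {\it slope} of a boundary point is its image in the model chamber $\Delta_{mod}$. Let $e(x,\xi,r)$ be the point at distance $r$ from $x$ on the ray $[x,\xi)$. Convexity of the distance gives
\begin{equation}\label{exp}
d(e(x,\xi,r),e(x',\xi',r'))\le d(x,x')+r\,d_T(\xi,\xi')+|r-r'| .
\end{equation}

We fix a maximal flat $\A$, identified with $\R^k$ with origin $o$, and a closed Weyl chamber $\A^+$ with vertex $o$. Let $c_+$ and $c_-$ be the chambers at infinity of $\A^+$ and $-\A^+$, let $P$ and $P^-$ be their stabilizers in $G$, and let $N$ be the unipotent radical of $P$. In the product of the maximal split tori belonging to $\A$ we fix a discrete subgroup $\Lambda\simeq\Z^k$ which acts on $\A$ as a lattice of translations. We identify $\lambda\in\Lambda$ with the vector $\lambda o$, and we denote by $r_\Lambda$ the covering radius of this lattice.

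One has $X=N\A$, and $\pi(ny)=y$, for $n\in N$ and $y\in\A$, defines a $1$-Lipschitz map $\pi:X\to\R^k$. For $v\in\A^+$ and $x=ny$ we put $x+v=n(y+v)$. This is the motion along the rays which end at the point of $c_+$ of direction $v$. It commutes with the group $N\Lambda$, and
\begin{equation}\label{flow}
\pi(x+v)=\pi(x)+v,\qquad d(x+v,x'+v')\le d(x,x')+|v-v'| .
\end{equation}

For $g\in G$ put $|g|=d(o,go)$. Realize each ${\bf G}(K_v)$ as a closed group of matrices of determinant one in which the split torus is diagonal, and let $\|\cdot\|$ be the maximum over $v$ of the operator norms. Put
$$
U_t=\{g\in G\mid \|g^{\pm1}-1\|<e^{-t}\},\qquad N_t=N\cap U_t .
$$
Since $\log\|g\|\le C|g|+C$, for $t\ge0$ we have
\begin{equation}\label{U}
U_tU_t\subset U_{t-2},\qquad gU_tg^{-1}\subset U_{t-C|g|-C},\qquad |u|\le Ce^{-t}\ \mbox{ for }u\in U_t .
\end{equation}
Fix $a\in\Lambda$ in the interior of $\A^+$. For $n\in N$, conjugation by $a^{-1}$ contracts each nonzero entry of $n-1$ by a definite factor. Hence
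\begin{equation}\label{contr}
a^{-m}na^m\in U_{cm-C|n|-C}\qquad(n\in N,\ m\ge0).
\end{equation}

\begin{lemma}\label{press}
There is $v_0\in\A^+$, with $v_0+v\in\A^+$ whenever $|v|\le1$, which has the following property. If $p\in N\Lambda$, $R\ge1$, $d(x,po)\le R$ and $v\in Rv_0+\A^+$, then $x+v$ is at distance at most $1$ from the flat $p\A$.
\end{lemma}

\begin{proof}
We may take $p=1$. Write $x=ny$. Then $|y|\le R$ and $|n|\le2R$. By (\ref{U}) and (\ref{contr}) there is $m\le CR$ with $d(na^mo,a^mo)\le1$. If $v_0$ is a large multiple of the vector $a$, then $y+v=a^mo+v'$ with $v'\in\A^+$. So $x+v=na^mo+v'$, and by (\ref{flow}) this point is within distance $1$ of $a^mo+v'\in\A$.
\end{proof}

The next lemma is due to Leuzinger and Young \cite{LY1} for symmetric spaces.

\begin{lemma}\label{opp}
There are a nonempty open set $W\subset N$, a neighborhood $W_0$ of $1$ in $N$ and a compact set $W_1\subset N$ containing $W$ with the following property. For $w\in W$ and $w_0\in W_0$ the chambers $wc_-$ and $w_0c_-$ are opposite, and every chamber of the apartment they span belongs to $W_1c_-$.
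\end{lemma}

\begin{proof}
The chambers opposite to a given one form an open dense subset of $G/P$. So some chamber is opposite to all the chambers of $\partial_\infty\A$. Translating, we find an apartment all of whose chambers are opposite to $c_+$. The map $n\mapsto nc_-$ is a homeomorphism from $N$ onto the set of chambers opposite to $c_+$. We may therefore suppose that our apartment is spanned by $c_-$ and some $wc_-$. Opposition is an open condition, and the chambers of an apartment depend continuously on a pair of opposite chambers spanning it. Small neighborhoods $W$ of $w$ and $W_0$ of $1$ will do.
\end{proof}

\subsection{Exponential mixing}

Let $\mu$ be the invariant probability measure on $\Gamma\backslash G$. Fix a compact open subgroup of the product of the non-archimedean factors of $G$. The $C^l$ norms below are taken along the archimedean factors, with respect to left invariant vector fields.

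\begin{theorem}\label{mix}
There are $\kappa>0$, $l$ and $C$ such that, if $\varphi_1,\varphi_2$ are real functions on $\Gamma\backslash G$ invariant under an open subgroup of index $\iota$ in the fixed one, then for all $g\in G$
$$
\left|\int\varphi_1(xg)\varphi_2(x)\,d\mu-\int\varphi_1\,d\mu\int\varphi_2\,d\mu\right|\le C\iota^Ce^{-\kappa|g|}\|\varphi_1\|_{C^l}\|\varphi_2\|_{C^l}.
$$
\end{theorem}

For number fields see \cite[\S3]{GMO}, and \cite[Theorem 1.12 and \S3]{KM} when $S$ is archimedean. For function fields it is the decay of matrix coefficients in higher rank \cite{Oh}. As \cite{Oh} excludes characteristic $2$, we recall a standard argument which does not.

Choose the place $v$ at which $g$ is largest. By strong approximation, $G_v={\bf G}(K_v)$ has no invariant vectors in $L^2_0(\Gamma\backslash G)$. The other components of $g$ commute with $G_v$, so it suffices to treat $g\in G_v$. By the Cartan decomposition we may take $g=z$ in the finitely generated semigroup of positive translations given by cocharacters. Let $U\subset G_v$ be a compact open subgroup with an Iwahori factorization. In a unitary representation without invariant vectors, let $e_U$ be the projection on the $U$-fixed vectors. The contractions $T_z=e_Uze_U$ satisfy $T_zT_{z'}=T_{zz'}$. For $z\ne1$ the groups $z^{-m}Uz^m$, $m\ge0$, generate an unbounded open subgroup, which is $G_v$ by \cite{Pr}. Since $G_v$ is compactly generated, those with $m\le m_0$ suffice. If $\|T_z^{m_0}\|$ were close to $1$, some unit vector would be almost invariant under all of these groups, contrary to property (T). Hence $\|T_z\|\le Ce^{-c|z|}$. Apply this to $L^2_0\otimes\overline{L^2_0}$, which has no invariant vectors by the Howe--Moore theorem, and to the $U$-averages of $\varphi_i\otimes\overline{\varphi_i}$, for $\varphi_i\in L^2_0$. The resulting coefficient is the mean of $|\langle u'zu\varphi_1,\varphi_2\rangle|^2$ over $u,u'\in U$. It is at least $c\iota^{-2}|\langle z\varphi_1,\varphi_2\rangle|^2$, which proves the estimate.

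\begin{cor}\label{sets}
For open sets $Y,Y'\subset\Gamma\backslash G$, $t\ge1$ and $g\in G$,
$$
\mu(Yg\cap Y')\le\mu(YU_t)\,\mu(Y'U_t)+e^{Ct-\kappa|g|}.
$$
\end{cor}

\begin{proof}
Convolve the indicator function of $YU_{t+2}$ with a bump function supported in $U_{t+2}$. The result lies between the indicator functions of $Y$ and $YU_t$. Its $C^l$ norm and the index $\iota$ are at most $e^{Ct}$. Do the same for $Y'$ and apply Theorem \ref{mix}.
\end{proof}

\section{Random flats: intersections with the cusps and equidistribution}\label{flats}

\subsection{The high points of a random flat}

We put
$$
q=2(k+1)^{3^k},\qquad L_j=2^{qj^2}.
$$

\begin{definition}
A subset of $\R^k$ is $j$-sparse if the distance between two of its points never belongs to $[2^jL_j,L_{j+1}]$.
\end{definition}

\begin{proposition}\label{sparse}
For every sufficiently large $j_0$ there are a number $T_1$ and open sets $E_J\subset\Gamma\backslash G$, $J\ge j_0$, with the following properties.
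\begin{itemize}
\item[(a)] For every $g\in G$ the set $\{\lambda\in\Lambda\mid \hgt(g\lambda o)>T_1,\ \Gamma g\lambda\notin E_J\}$ is a union of sets $B_j$, $j_0\le j<J$, where $B_j$ is $j$-sparse.
\item[(b)] $\mu(E_JU_t)\le\exp(-(3/2)^J)$ for $t\ge CL_J$, where $C$ does not depend on $j_0$.
\end{itemize}
\end{proposition}

\begin{proof}
For $r\in\R$ let $E_{j_0}(r)=\{\Gamma g\mid\hgt(go)>r\}$, and define inductively
$$
E_{j+1}(r)=\{x\in E_j(r)\mid x\lambda\in E_j(r)\mbox{ for some }\lambda\in\Lambda,\ 2^jL_j\le|\lambda|\le L_{j+1}\}.
$$
We shall take $E_J=E_J(T_1)$. Then (a) holds with $B_j=\{\lambda\mid\Gamma g\lambda\in E_j\setminus E_{j+1}\}$.

Whether $\Gamma g$ belongs to $E_j(r)$ depends only on the set of $\lambda$ with $|\lambda|\le2L_j$ and $\hgt(g\lambda o)>r$, and membership persists when this set grows. By (\ref{U}), replacing $g$ by $gu$ with $u\in U_{CL_j}$ changes these heights by at most $2^{-j}$. Hence
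\begin{equation}\label{thick}
E_j(r)U_{CL_j}\subset E_j(r-2^{-j}).
\end{equation}
Put $r_j=T_1-2^{1-j}$, so that $r_{j+1}-2^{-j}=r_j$, and put $\mu_j=\mu(E_j(r_j))$. We apply Corollary \ref{sets} with $Y=Y'=E_j(r_{j+1})$ and sum over $\lambda$. By (\ref{thick}),
$$
\mu_{j+1}\le CL_{j+1}^k\left(\mu_j^2+e^{CL_j-\kappa2^jL_j}\right).
$$
Since $\log L_{j+1}$ is quadratic in $j$, for $j\geq j_0$ and $j_0$ large the bound $\mu_j\le\exp(-(3/2)^j)$ passes from $j$ to $j+1$. It holds for $j=j_0$ when $T_1$ is large, because $\mu$ is finite. Now (b) follows from (\ref{thick}).
\end{proof}

\subsection{Translates of a small piece of $N$}

The flats of Section \ref{below} are random only through the action of a very small part of $N$. Margulis' thickening argument shows that this is enough far away from the basepoint. Let $\nu_t$ be the normalized Haar measure of $N_t$.

\begin{lemma}\label{equi}
Let $g\in G$, $t\ge C(1+\hgt(go))$, $w\in W_1$ and $z\in\Lambda\cap(-\A^+)$. For every open set $E\subset\Gamma\backslash G$,
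$$
\nu_t\{u\in N_t\mid\Gamma guwz\in E\}\le C\mu(EU_{t-C})+e^{Ct-\kappa|z|}.
$$
\end{lemma}

\begin{proof}
Let $Y_0$ be the set on the left, and let
$$
Y_1=\{uwpw^{-1}\mid u\in Y_0,\ p\in P^-\cap U_t\}\subset U_{t-C},\qquad Y=\Gamma gY_1w .
$$
The product map $N\times P^-\to G$ is an analytic isomorphism onto an open set, and $U_t$, $N_t$, $P^-\cap U_t$ are comparable to balls of radius $e^{-t}$ in analytic charts. So the Haar measure $\varrho_t$ of $U_t$ satisfies $\varrho_t\ge e^{-Ct}$ and $\varrho_{t-1}\le C\varrho_t$. For the same reason, and as $W_1$ is compact, $Y_1$ has measure at least $c\,\nu_t(Y_0)\varrho_t$.

We may suppose $|g|=\hgt(go)$. By (\ref{U}) and the discreteness of $\Gamma$, the map $y\mapsto\Gamma gy$ is injective on $U_{t-C}$. Thus
$$
\mu(Y)\ge c\,\nu_t(Y_0)\varrho_t,\qquad \mu(YU_t)\le C\varrho_t .
$$
Since $z\in-\A^+$, the map $p\mapsto z^{-1}pz$ does not expand the entries of $p-1$ for $p\in P^-$. Therefore $Yz\subset EU_{t-C}$. Corollary \ref{sets} gives
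$$
\mu(Y)=\mu(Yz\cap EU_{t-C})\le C\varrho_t\,\mu(EU_{t-C}U_t)+e^{Ct-\kappa|z|},
$$
and we divide by $c\varrho_t$.
\end{proof}

\section{Lipschitz filling below the rank}\label{below}

Let $1\le n\le k-1$. After rescaling, we are given a $1$-Lipschitz map $f:\partial D\to X_T$, where $D=[0,M]^n$. A geodesic cone extends it to a $C$-Lipschitz map $f:D\to X$. We put $\delta(s)=d(s,\partial D)$, so that $\hgt(f(s))\le T+C\delta(s)$.

We fix a Whitney triangulation of the interior of $D$, and for a simplex $\sigma$ of any dimension we put $R_\sigma=\min_\sigma\delta$. Thus each simplex meets at most $C$ others, $\delta\le CR_\sigma$ on $\sigma$, and each $n$-simplex is $C$-bilipschitz to a regular simplex of side $R_\sigma$.

\subsection{A field of directions}

\begin{proposition}\label{dir}
There are elements $g_\sigma\in N\Lambda$ with $d(g_\sigma o,f(\sigma))\le C(R_\sigma+1)$ such that every family $\omega=(\omega_\sigma)$ of elements of $W$, indexed by all the simplices, determines a map $\xi^\omega$ from the interior of $D$ to $\partial_\infty X$ with the following properties.
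\begin{itemize}
\item[(a)] On $\sigma$ the map $\xi^\omega$ is $C/R_\sigma$-Lipschitz for $d_T$, and it takes its values in chambers $g_\sigma wc_-$ with $w\in W_1$.
\item[(b)] Its restriction to $\sigma$ depends only on the chambers $c_\tau=g_\tau\omega_\tau c_-$, $\tau\subset\sigma$, and it does so continuously for the cone topology. If a second family has chambers $uc_\tau$, $\tau\subset\sigma$, for some $u\in N$, then its map equals $u\xi^\omega$ on $\sigma$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose $p_\sigma\in N\Lambda$ with $d(p_\sigma o,f(\sigma))\le r_\Lambda$. For $\sigma$ of dimension $d$ put $a_\sigma=a^{m_d\lceil R_\sigma\rceil}$ and $g_\sigma=p_\sigma a_\sigma$. We choose the integers $0=m_0<m_1<\dots<m_n$ so that
\begin{equation}\label{nest}
g_\tau W_1c_-\subset g_\sigma W_0c_-\qquad\mbox{for }\tau\subsetneq\sigma .
\end{equation}
To see that this is possible, let $w\in W_1$ and write $p_\sigma^{-1}g_\tau w=n'\lambda$ with $n'\in N$ and $\lambda\in\Lambda$. Then $|n'|\le C(m_{d-1}+1)\lceil R_\sigma\rceil$. As $\Lambda$ fixes $c_-$, we have $g_\sigma^{-1}g_\tau wc_-=a_\sigma^{-1}n'a_\sigma c_-$. By (\ref{contr}) this lies in $W_0c_-$ if $m_d$ is large in terms of $m_{d-1}$.

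We construct $\xi=\xi^\omega$ by induction on the skeleta, in such a way that the slope of $\xi(s)$ does not depend on $\omega$. A vertex $\sigma$ is sent to the barycenter of $c_\sigma$. Suppose that $\xi$ is defined on $\partial\sigma$. Its slope is a $C/R_\sigma$-Lipschitz map from a set of dimension at most $k-2$ and of diameter at most $CR_\sigma$ to the simplex $\Delta_{mod}$, which has dimension $k-1$. So some $\theta\in\Delta_{mod}$, chosen independently of $\omega$, is at distance at least $c$ from its image. Let $\xi_\sigma$ be the point of $c_\sigma$ whose antipodes have slope $\theta$. Then
$$
d_T(\xi_\sigma,\xi(y))\le\pi-c\qquad\mbox{for all }y\in\partial\sigma .
$$
We map the segment from the barycenter of $\sigma$ to $y$, at constant speed, onto the geodesic from $\xi_\sigma$ to $\xi(y)$. By the CAT(1) inequality this extension is $C/R_\sigma$-Lipschitz. The constants change only $n$ times.

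By (\ref{nest}) and Lemma \ref{opp}, $\xi(y)$ lies in a chamber opposite to $c_\sigma$, and the apartment spanned by the two consists of chambers of $g_\sigma W_1c_-$. The geodesic lies in this apartment, which proves (a). Since the two chambers are opposite, the slopes along the geodesic are determined by the slopes of its ends, and the induction continues. Property (b) follows from the construction, because the apartment depends continuously and equivariantly on the two chambers.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

\step1 We choose the $\omega_\sigma$ independently and uniformly for the Haar measure in $W$. For a constant $A\ge1$ we put
$$
\Omega^\omega(s)=e\big(f(s),\xi^\omega(s),A\delta(s)\big),
$$
and $\Omega^\omega=f$ on $\partial D$. By (\ref{exp}) and Proposition \ref{dir}, (a), this map is $CA$-Lipschitz for every $\omega$. The required filling will be
\begin{equation}\label{Phi}
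\Phi(s)=\Omega^\omega(s)+\big(2\delta(s)v_0+v(s)\big),
\end{equation}
for a suitable $\omega$ and a suitable $1$-Lipschitz map $v:D\to\R^k$ with $|v|\le\delta$. For any such $v$ and $s\in\sigma$, the vector in parentheses belongs to $R_\sigma v_0+\A^+$. So $\Phi$ is well defined, it extends $f|_{\partial D}$, and it is $CA$-Lipschitz by (\ref{flow}). It remains to bound its height.

We fix $C_0$ such that $R_\sigma+(2|v_0|+1)\delta+1+r_\Lambda\le C_0R_\sigma$ on every $\sigma$ with $R_\sigma\ge1$. We also fix $m=m(A)$ such that the image of any $n$-simplex $\sigma$ under $\Omega^\omega$ is covered by $m$ balls of radius $R_\sigma/2$ centered on this image.

The constants are chosen in the following order. First comes $A$, in Step 2; it depends only on $\Gamma$. Next comes $j_0$, large in terms of $A$, which determines $T_1$ and the sets $E_J$ of Proposition \ref{sparse}. Last comes a large number $R_0\ge T$. The constants denoted by $C$ depend on none of these choices.

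We call an $n$-simplex $\sigma$ {\it large} if $R_\sigma\ge R_0$. We then denote by $J_\sigma$ the greatest $J$ with $L_J\le\sqrt{R_\sigma}$. A large simplex is {\it good} for $\omega$ if there are $p_1,\dots,p_m\in N\Lambda$ such that
\begin{equation}\label{good}
\Omega^\omega(\sigma)\subset\bigcup_{i=1}^mB(p_io,R_\sigma),\qquad
\Gamma p_i\lambda\notin E_{J_\sigma}\ \mbox{ for all $i$ and all }\lambda\in\Lambda,\ |\lambda|\le C_0R_\sigma .
\end{equation}
This is an open condition on $(\omega_\tau)_{\tau\subset\sigma}$.

\step2 We show that, for a suitable $A$, the probability that $\sigma$ is not good tends to $0$ as $R=R_\sigma\to\infty$, uniformly in $f$ and $\sigma$. Write $J=J_\sigma$, and put $t=C_1R$, where $C_1$ is large compared with the constants $C$ below.

For $u\in N_t$ put $\tilde u=g_\sigma ug_\sigma^{-1}\in N$, and
$$
\omega^u_\tau=(g_\tau^{-1}\tilde ug_\tau)\,\omega_\tau\qquad(\tau\subset\sigma).
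$$
The chambers of the family $\omega^u$ are the $\tilde uc_\tau$. Since $|g_\tau^{-1}g_\sigma|\le CR$, the element $g_\tau^{-1}\tilde ug_\tau$ belongs to $N_R$. Translation by it preserves the Haar measure, and moves $W$ off itself by a set of measure $o(1)$. Therefore the probability that $\sigma$ is not good exceeds by at most $o(1)$ the probability that all the $\omega^u_\tau$ lie in $W$ and $\sigma$ is not good for $\omega^u$. We average over $u$ and apply Fubini's theorem. It then suffices to fix $\omega$ and to bound the $\nu_t$-measure of the set of such $u$.

Choose $s_1,\dots,s_m\in\sigma$ such that the balls of radius $R/2$ around the points $\Omega^\omega(s_i)$ cover $\Omega^\omega(\sigma)$. Choose $p_i\in N\Lambda$ with $d(p_io,\Omega^\omega(s_i))\le r_\Lambda$. By (\ref{U}), $\tilde u$ moves the points of $f(\sigma)$ by at most $C$. By Proposition \ref{dir}, (b), and (\ref{exp}), the maps $\Omega^{\omega^u}$ and $\tilde u\,\Omega^\omega$ are then at distance at most $C$ on $\sigma$. So the elements $\tilde up_i$ satisfy the first condition of (\ref{good}) for $\omega^u$. We estimate how often they fail the second.

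Fix $i$, and fix $\lambda$ with $|\lambda|\le C_0R$. The point $\xi^\omega(s_i)$ lies in $g_\sigma wc_-$ for some $w\in W_1$. The ray from $g_\sigma wo$ to this point lies in $g_\sigma w(-\A^+)$, and it stays within $CR$ of the ray from $f(s_i)$. Hence there is $z\in\Lambda\cap(-\A^+)$ with $|z|\ge AR-C$ and $d(g_\sigma wzo,\Omega^\omega(s_i))\le CR$. It follows that
$$
p_i\lambda=g_\sigma wzy\ \mbox{ with }|y|\le CR,\qquad\mbox{and}\qquad \tilde up_i\lambda=g_\sigma uwzy .
$$
We apply Lemma \ref{equi} with $g=g_\sigma$ and $E=E_Jy^{-1}$. This is allowed, because $\hgt(g_\sigma o)\le T+CR\le CR$. By (\ref{U}) we have $EU_{t-C}\subset E_JU_{t-CR}\,y^{-1}$, and $t-CR\ge CL_J$. Proposition \ref{sparse}, (b), gives
$$
\nu_t\{u\mid\Gamma\tilde up_i\lambda\in E_J\}\le C\exp(-(3/2)^J)+e^{CC_1R-\kappa(AR-C)} .
$$
We now fix $A$ so that the last term is at most $e^{-R}$ for $R\geq 1$. There are at most $CmR^k$ pairs $(i,\lambda)$. Since $J\ge c\sqrt{\log R}$, we have $(3/2)^J/\log R\to\infty$. So the sum over all the pairs tends to $0$, as claimed.

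There are finitely many large simplices. The event that $\sigma$ is good is independent of the family of the corresponding events for the simplices disjoint from $\sigma$, and $\sigma$ meets at most $C$ simplices. If $R_0$ is large, the Lov\'asz local lemma \cite{EL} provides an $\omega$ for which all large simplices are good. We fix it, and we denote by $p_{\sigma,i}$ the elements given by (\ref{good}).

\step3 We construct $v$. The map $\psi=\pi\circ\Omega^\omega+2\delta v_0$ from $D$ to $\R^k$ is $H$-Lipschitz, with $H=CA$. By (\ref{flow}), $\pi\circ\Phi=\psi+v$. For $\sigma$ large and $i\le m$ put
$$
B_{\sigma,i}=\{\pi(p_{\sigma,i}o)+\lambda\mid\lambda\in\Lambda,\ |\lambda|\le C_0R_\sigma,\ \hgt(p_{\sigma,i}\lambda o)>T_1\}.
$$
By (\ref{good}) and Proposition \ref{sparse}, (a), this set is a union of $j$-sparse sets $B_{\sigma,i,j}$, $j_0\le j<J_\sigma$. We shall arrange that
\begin{equation}\label{avoid}
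d\big((\psi+v)(\sigma),B_{\sigma,i}\big)\ge L_{j_0}\qquad\mbox{for all large $\sigma$ and all }i .
\end{equation}

We put $\psi_j=\psi$ for $j\ge\max J_\sigma$, and we define $\psi_j=\psi_{j+1}+w_j$ by descending induction down to $j=j_0$. The map $w_j$ will be $2^{-j}$-Lipschitz, so all the $\psi_j$ are $(H+1)$-Lipschitz.

Let $\ell_j=2^{-j}L_{j+1}$ and let $Q$ be a cube of the grid of side $\ell_j$ in $\R^n$. Consider a large simplex $\sigma$ with $J_\sigma>j$ which meets $Q$. Since $\ell_j\le\sqrt{R_\sigma}$, there are at most $C$ such simplices. For $i\le m$, consider the points of $B_{\sigma,i,j}$ within distance $\ell_j$ of $\psi_{j+1}(Q\cap D)$. Their mutual distances are at most $((H+1)\sqrt n+2)\ell_j$, which is less than $L_{j+1}$ if $j_0$ is large. By sparseness they are less than $2^jL_j$. We select one of these points, if there is any. Let $Y_Q$ be the set of points selected for all $\sigma$ and $i$. It has at most $Cm$ elements.

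If $j_0$ is large in terms of $H$ and $m$, Lemma \ref{gp} of the Appendix applies with $\varepsilon=2^{-j}$ and $\ell=\ell_j$. It gives a $2^{-j}$-Lipschitz map $w_j$, with $|w_j|\le2^{-j}\ell_j=4^{-j}L_{j+1}$, such that $\psi_j(Q\cap D)$ is at distance at least
$$
2^{-qj}\ell_j=2^{(q-1)j+q}L_j\ge2^{j+1}L_j
$$
from $Y_Q$. It is therefore at distance at least $2^jL_j$ from all the points considered above, and at distance at least $\ell_j/2$ from the other points of $B_{\sigma,i,j}$. Thus $d(\psi_j(\sigma),B_{\sigma,i,j})\ge2L_j$. The later corrections have total size at most $\sum_{j_0\leq j'<j}4^{-j'}L_{j'+1}\le L_j$. Hence $v=\sum_jw_j$ satisfies (\ref{avoid}), and it is $1$-Lipschitz.

Finally, suppose $w_j(s)\ne0$. Then $s$ is within $C\sqrt{R_\sigma}$ of a large simplex $\sigma$ with $J_\sigma>j$. So $\delta(s)\ge R_\sigma/2\ge L_{j+1}$, and $|w_j(s)|\le4^{-j}\delta(s)$. This shows that $|v|\le\delta$.

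\step4 We bound the height of the map (\ref{Phi}). If $s$ lies in no large simplex, then $\delta(s)\le CR_0$ and $\hgt(\Phi(s))\le T+CAR_0$.

Let $s$ lie in a large simplex $\sigma$. By (\ref{good}) there is $p=p_{\sigma,i}$ with $d(\Omega^\omega(s),po)<R_\sigma$. By Lemma \ref{press}, $\Phi(s)$ is within distance $1+r_\Lambda$ of a point $p\lambda o$, $\lambda\in\Lambda$. By the choice of $C_0$ we have $|\lambda|\le C_0R_\sigma$. Applying $\pi$, we see that $\pi(po)+\lambda$ is within $1+r_\Lambda<L_{j_0}$ of $(\psi+v)(s)$. By (\ref{avoid}) it does not belong to $B_{\sigma,i}$. So $\hgt(p\lambda o)\le T_1$, and $\hgt(\Phi(s))\le T_1+1+r_\Lambda$.

The theorem follows, with $T'=\max(T+CAR_0,\ T_1+1+r_\Lambda)$.\qed

\section{Filling above the rank}\label{above}

In this section $X$ is a symmetric space and $n>k$.

\subsection{Polynomial filling in lattices}

The flow in the next lemma is the one used by Leuzinger \cite{L2} to prove the linear inequality in $X$. We also keep track of where the filling lies.

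\begin{lemma}\label{log}
Every $(n-1)$-cycle $\alpha$ in $X$ of mass at most $V$, $V\ge2$, bounds a chain of mass at most $CV$ contained in the $C\log V$-neighborhood of its support.
\end{lemma}

\begin{proof}
The differential of $x\mapsto x+tv_0$ has $k$ singular values equal to $1$, and the others are at most $e^{-ct}$. As $n>k$, it contracts $n$-vectors by $e^{-ct}$. Let $\beta$ be the chain swept out by $\alpha$ for $0\le t\le t_1$. Its tangent $n$-vectors at time $t$ are the images of those at time $0$. So the part swept out after time $t$ has mass at most $CVe^{-ct}$.

Let $d_\alpha$ be the distance to the support of $\alpha$. The part of $\beta$ in $\{d_\alpha>r\}$ has mass at most $CVe^{-cr}$. Given $\varepsilon>0$, take $r=C_\varepsilon\log V$ so that this mass is less than $\varepsilon$. Take $t_1$ so large that the final cycle lies in $\{d_\alpha>r+1\}$. By the coarea inequality, for some $r'\in[r,r+1]$ the part of $\beta$ in $\{d_\alpha\le r'\}$ is a homology between $\alpha$ and a cycle of mass at most $\varepsilon$. For a small $\varepsilon=\varepsilon(X)$, the deformation theorem fills the latter cycle with bounded mass at bounded distance from its support.
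\end{proof}

\noindent{\bf Proof of Theorem \ref{T2}.}\quad (1) Let $\alpha$ be a cycle in $X_0$. The filling of Lemma \ref{log} lies in $X_{C\log V}$, where the retraction $\rho$ of Theorem \ref{retr} is $V^C$-Lipschitz. Its image under $\rho$ fills $\alpha$ in $X_0$ and has mass at most $CV^{1+nC}$.

\smallskip

(2) The lattice is arithmetic, for a $\Q$-simple group of $\Q$-rank $r\ge1$. Let $N'A'M'$ be the Langlands decomposition of a minimal parabolic $\Q$-subgroup. Let $X=N'\times A'\times X'$ be the corresponding horospherical coordinates, where the symmetric space $X'$ of $M'$ has rank $j=k-r$. Put $d=\dim N'$. We have $d>r$. Otherwise the irreducible system of $\Q$-roots would be $A_1$ with multiplicity one, and $k$ would be $1$. We take $n=d+j>k$.

Let $\eta$ be the product of two pulled back forms: the Haar form of $N'$, and the volume form of a maximal flat $F\subset X'$ under the nearest point projection. It is a closed $n$-form on $X$. Let $\zeta\in\bigwedge^d{\mathfrak g}$ be a rational vector representing the Lie algebra of $N'$. The norm of the first form at $go$ is a constant multiple of $\|{\rm Ad}(g)^{-1}\zeta\|^{-1}$. The orbit $\Gamma\zeta$ consists of nonzero vectors of a lattice, and $\Gamma\backslash X_T$ is compact. So $\eta$ is bounded on every $X_T$.

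Fix a ball in $N'$ and dilate it by the element $\exp(LY)$ of $A'$, where all the roots of $N'$ are large on the fixed vector $Y$. Let $m_L$ be the Haar measure of the dilated ball; $\log m_L$ has order $L$. Let $\beta_L$ be the product of this set with $\{1\}\subset A'$ and with the ball of radius $L$ in $F$. Moving in the latter ball preserves the volume of the $N'$-fibers and distorts their metric by at most $e^{CL}$. If the roots are large enough on $Y$, the boundary of each fiber therefore has area at most $Cm_Le^{-L}$. Hence $\partial\beta_L$ has mass at most $V_L=Cm_LL^{j-1}$, while $|\int_{\beta_L}\eta|\ge cm_LL^j$.

Since $\Gamma\cap N'M'$ is cocompact in $N'M'$, all the $\beta_L$ lie in a fixed $X_T$. The cycle $\rho(\partial\beta_L)$ has mass at most $CV_L$, and it is homologous to $\partial\beta_L$ through a chain of mass at most $CV_L$ at bounded height. By Stokes' theorem each of its fillings in $X_0$ has mass at least $cLV_L-CV_L$, which has order $V_L\log V_L$.\qed

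\subsection{Exponents in products of hyperbolic spaces}

We prove Theorem \ref{T3}. The upper bound combines approximation at successive scales, as in \cite{FF} and \cite{Y3}, with the device of flowing upwards in high degrees and downwards in low degrees, familiar from $L^p$-cohomology \cite{Pa}. We put $h=\sum c_it_i$, and we may suppose that all the factors have curvature $-1$.

\step1 We prove the lower bound for $\mathcal H$. Let $b$ be as in the definition of $\gamma_n$, and put $s=\max(b_i-1)/c_i>0$ and $s'=\min b_i/c_i$. Let $o_i=(0,1)$, and let $Z_i$ be a totally geodesic hemisphere of dimension $b_i$ with top point $o_i$. Its part in $\{t_i\ge-u\}$ has volume at most $C(1+u)2^{(b_i-1)u}$. So the compact chain $\beta_L=(\prod Z_i)\cap\{h\ge-L\}$ has mass at most $L^C2^{sL}$ for large $L$. By the coarea inequality, every interval of length one contains an $L$ for which $\partial\beta_L$ satisfies a bound of the same form. This cycle lies in $\{h=-L\}$, which is isometric to $\mathcal H$.

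In the Poincar\'e ball centered at $o_i$, $Z_i$ is a linear disk. Let $\eta_i$ be the constant $b_i$-form giving its Euclidean volume. The hyperbolic norm of $\eta_i$ is at most $Ce^{-b_id(\cdot,o_i)}\le C2^{-b_i|t_i|}$. So the closed form $\eta=\eta_1\wedge\dots\wedge\eta_k$ has norm at most $C2^{-s'L}$ on $\{h=-L\}$, while $\int_{\beta_L}\eta\ge c$. Every filling of $\partial\beta_L$ in the horosphere thus has mass at least $c2^{s'L}$. This gives the exponent $s'/s$.

\step2 We describe two contractions of one factor $\hip^{a+1}$. For $t\in\Z$ let ${\mathcal F}_t$ be the cellular chain complex of the grid of side $2^t$ in $\R^a$, and let $\sS:{\mathcal F}_{t+1}\to{\mathcal F}_t$ be subdivision. For $x\in{\mathcal F}_t$ let $[x]$ be its copy at level $t$, and let $\langle x\rangle$ be its product with $[t-1,t]$. We say that both have level $t$. These chains define a cell structure with finitely many isometry types of cells, and
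$$
\partial\langle x\rangle=[x]-[\sS x]-\langle\partial x\rangle .
$$

For $a=1$, collapse either all the left halves or all the right halves of the edges of ${\mathcal F}_{t+1}$. This gives a chain map $\sP:{\mathcal F}_t\to{\mathcal F}_{t+1}$, and a homotopy $\sG$ on ${\mathcal F}_t$ which sends each midpoint to the collapsed edge, suitably oriented. They satisfy
$$
\sP\sS=1,\qquad1-\sS\sP=\partial\sG+\sG\partial,\qquad\sG\sS=0 .
$$
For general $a$ we take the tensor product of the maps $\sP$, and the homotopy $\sum\sS\sP\otimes\dots\otimes\sS\sP\otimes\sG\otimes1\otimes\dots\otimes1$. The same identities hold. We choose left or right at random, independently for each level and each coordinate. For a cube $x$ of dimension $d$, $\sP^jx$ is then a cube with probability $2^{-dj}$ and is zero otherwise, whereas $\sS^jx$ consists of $2^{dj}$ cubes. Put
$$
\sU[x]=\sum_{j\ge0}\big([\sG\sP^jx]-\langle\sP^{j+1}x\rangle\big),\qquad
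\sD[x]=\sum_{j\ge0}\langle\sS^jx\rangle,\qquad \sU\langle x\rangle=\sD\langle x\rangle=0 .
$$
These chains are locally finite, and telescoping gives $\partial\sU+\sU\partial=\partial\sD+\sD\partial=1$. We truncate both operators.

\smallskip
$\bullet$ For $b\ge1$ let $\sU_b$ equal $\sU$ in degrees at least $b$, and $0$ in lower degrees. The chain map $1-\partial\sU_b-\sU_b\partial$ vanishes in degrees greater than $b$. Both it and $\sU_b$ send a cell of level $t$ to a chain of levels at least $t-1$, with on average at most $C2^{-bj}$ cells of level $t+j$.

\smallskip
$\bullet$ For $b\ge0$ let $\sD_b$ equal $\sD$ in degrees at most $b$, and $0$ in higher degrees. The chain map $1-\partial\sD_b-\sD_b\partial$ vanishes in degrees at most $b$, and in all degrees if $b\ge a$. Both it and $\sD_b$ send a cell of level $t$ to a chain of levels at most $t$, with at most $C2^{bj}$ cells of level $t-j$.

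\step3 We pass to $X$, with the product cell structure and independent random choices in the factors. The {\it depth} of a cell is $\sum c_it_i$, where the $t_i$ are its levels. If $1-\Pi_i=\partial\sK_i+\sK_i\partial$ in each factor, then
$$
\Pi=\Pi_1\otimes\dots\otimes\Pi_k,\qquad \sK=\sum_i\Pi_1\otimes\dots\otimes\Pi_{i-1}\otimes\sK_i\otimes1\otimes\dots\otimes1
$$
satisfy $1-\Pi=\partial\sK+\sK\partial$, with the usual signs.

Let $s_-$ be the greatest $s>0$ with $\sum\lceil sc_i\rceil<n$; it exists because $n>k$. Let $s_+$ be the least $s>0$ such that either $\sum(\lfloor sc_i\rfloor+1)>n$ or $sc_i\ge a_i$ for some $i$. Let $\sK^\uparrow$ be obtained from $\sK_i=\sU_{\lceil s_-c_i\rceil}$, and $\sK^\downarrow$ from $\sK_i=\sD_{\lfloor s_+c_i\rfloor}$. In both cases $\Pi$ vanishes in degree $n$.

We note that $s_+/s_-\le\gamma_n$. Indeed, for $s_-<s<s_+$ we have $\sum\lceil sc_i\rceil\ge n\ge\sum(\lfloor sc_i\rfloor+1)$, so no $sc_i$ is an integer. If $s_-<s_+$, the integers $b_i=\lceil sc_i\rceil$ are thus constant on this interval. They satisfy $b_i\le a_i$, $\sum b_i=n$ and $(b_i-1)/c_i\le s_-<s_+\le b_i/c_i$.

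\step4 We prove the upper bound for $\mathcal H$. Each slab $\{|h|\le C\}$ has a Lipschitz retraction onto $\mathcal H$. By the deformation theorem it suffices to fill, in such a slab, a cellular $(n-1)$-cycle $\alpha$ with at most $V$ cells, all of bounded depth. We may suppose $V$ large.

Since $\alpha$ is a boundary in $X$ and $\Pi=0$ in degree $n$, we have $\Pi\alpha=0$. So $\beta=\sK^\uparrow\alpha$ satisfies $\partial\beta=\alpha$. For $L\in\Z$ let $m_L$ be the number of cells of $\beta$, with multiplicity, of depth in $[L,L+1)$. By Step 2, $m_L=0$ for $L<-C$, and the expectation of $m_L$ is at most $CV(1+|L|)^k2^{-s_-L}$. By Markov's inequality we can make the random choices so that
$$
m_L\le CV(1+|L|)^{k+2}\,2^{-s_-L}\qquad\mbox{for all }L .
$$
As $m_L$ is an integer, it vanishes unless $2^{s_-L}\le V(\log V)^C$.

Next, $\beta=\partial\sK^\downarrow\beta+\sK^\downarrow\alpha$, and the cells of $\sK^\downarrow\alpha$ have depth at most $C$. Let $\beta'$ be the part of $\sK^\downarrow\beta$ of positive depth, which is a finite chain. Then $\beta-\partial\beta'$ fills $\alpha$ and lies in a slab $\{|h|\le C\}$. Its mass is at most $C$ times the number of cells of $\beta$ and $\beta'$ of depth at most $C$. For a cell of depth about $L$, the image under $\sK^\downarrow$ has at most $C(1+|L|)^k2^{s_+L}$ cells of depth in $[0,C]$. Hence our filling has mass at most
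$$
C\sum_Lm_L(1+|L|)^k2^{s_+L}\le V^{\max(1,\,s_+/s_-)}(\log V)^C\le V^{\gamma_n}(\log V)^C .
$$

\step5 Let $\Gamma$ be an irreducible non-uniform lattice acting on $X$. It has $\Q$-rank one, and we may take for $X_0$ the complement of a family of disjoint open horoballs centered at regular points (see \cite[\S1 and \S2.4]{Dr}). The stabilizer in $\Gamma$ of each boundary horosphere acts cocompactly on it. So the solvable group $\mathcal H$ is unimodular, which means that $(c_i)$ is proportional to $(a_i)$.

The nearest point projection onto one closed horoball is a $1$-Lipschitz retraction of $X_0$ onto its horosphere. This gives the lower bound. For the upper bound, fill a cycle of mass $V$ in $X_0$ by a chain of mass $CV$ in $X$, using Lemma \ref{log}. Slice this chain at a distance $r\in(0,1)$ from $X_0$ so that the slices have total mass at most $CV$. Replace the part beyond each slice by a filling of the slice in its horosphere, and retract onto $X_0$. A slice of mass $V'$ costs at most $CV'(1+V')^{\gamma_n-1}\log^C(2+V')$. This follows from Step 4, and from the deformation theorem when $V'$ is small. The bound is superadditive in $V'$, which ends the proof.\qed

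\section{Appendix}

We prove the general position statement used in Section \ref{below}. Treating the cubes one color at a time, with rapidly decreasing perturbations, is Donaldson's method \cite{Do}. Recall that $q=2(k+1)^{3^k}$. For a cube $Q$, we denote by $3Q$ the concentric cube with three times the side.

\begin{lintro}\label{gp}
Let $n<k$ and $H,m\ge1$. There is $\varepsilon_0=\varepsilon_0(k,H,m)>0$ such that the following holds for $0<\varepsilon\le\varepsilon_0$ and $\ell>0$. Let $D\subset\R^n$ and let $\psi:D\to\R^k$ be $H$-Lipschitz. For each closed cube $Q$ of the grid of side $\ell$, let $Y_Q\subset\R^k$ have at most $m$ points. Then there is an $\varepsilon$-Lipschitz map $w:\R^n\to\R^k$ with $|w|\le\varepsilon\ell$, vanishing outside the cubes $3Q$ with $Y_Q\ne\emptyset$, such that
$$
d\big((\psi+w)(Q\cap D),Y_Q\big)\ge\varepsilon^q\ell\qquad\mbox{for all }Q .
$$
\end{lintro}

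\begin{proof}
By scaling we may take $\ell=1$. Color the cubes with $3^n$ colors according to their positions modulo $3$. For cubes of one color, the cubes $3Q$ have disjoint interiors. Let $\chi_Q:\R^n\to[0,1]$ be $1$-Lipschitz, equal to $1$ on $Q$ and to $0$ outside $3Q$. Put $\eta_1=\varepsilon^2$ and $\eta_{i+1}=\eta_i^{k+1}$.

At stage $i$ we add to the current map $\psi'$ the sum of the maps $\chi_Qw_Q$ over the cubes of color $i$. Here $w_Q\in\R^k$ has norm at most $\eta_i$, and $w_Q=0$ if $Y_Q=\emptyset$. This sum is $\eta_i$-Lipschitz and bounded by $\eta_i$. As $\sum\eta_i\le\varepsilon$, the map $\psi'$ remains $(H+1)$-Lipschitz, and the total perturbation $w$ satisfies the required bounds.

It remains to choose $w_Q$. The set $\psi'(Q\cap D)$ is covered by $C'\eta_{i+1}^{-n}$ balls of radius $\eta_{i+1}$, where $C'$ denotes constants depending on $k$ and $H$. So the vectors $w_Q$ for which $\psi'(Q\cap D)+w_Q$ comes within $3\eta_{i+1}$ of $Y_Q$ form a set of measure at most
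$$
C'm\,\eta_{i+1}^{k-n}\le C'm\,\eta_i^{k+1}.
$$
For $\varepsilon_0$ small this is less than the volume of the ball of radius $\eta_i$ in $\R^k$. We choose $w_Q$ in that ball and outside this set. The later stages move the map by at most $2\eta_{i+1}$. So the final distance to $Y_Q$ is at least $\eta_{i+1}\ge\eta_{3^n+1}\ge\varepsilon^q$.
\end{proof}

\end{document}
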